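\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Spin}{\mathrm{Spin}}

\title[Isoparametric foliation and curvature homogeneity]{Isoparametric foliation and curvature homogeneity of simply-connected manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isoparametric hypersurfaces in spheres have the same curvature tensor at all points, yet need not be homogeneous. We construct, for every $k$, closed simply-connected irreducible manifolds of positive Ricci curvature which are curvature homogeneous up to order $k$ but not locally homogeneous. The metrics depend on an isoparametric foliation and an arbitrary function, and both can be recovered from the metric. Their common curvature tensor may be taken arbitrarily close to that of an Einstein symmetric space. Thus Gromov's finiteness conjecture fails for simply-connected manifolds of positive Ricci curvature, however many derivatives of the curvature are prescribed.
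\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The \emph{$k$-model} of a connected Riemannian manifold $(M,g)$ at a point $q$ is the collection $(T_qM,g,R,\nabla R,\dots,\nabla^kR)$, taken up to linear isometry. Write $\mathcal{CH}_k$ for the class of manifolds whose $k$-model does not depend on the point. These are called \emph{curvature homogeneous up to order $k$}. They interpolate between the class $\mathcal H$ of locally homogeneous manifolds and the class $\mathcal S$ of manifolds of constant scalar curvature:
$$\mathcal H\subset\cdots\subset\mathcal{CH}_2\subset\mathcal{CH}_1\subset\mathcal{CH}_0\subset\mathcal S.$$
Singer (\cite{Sin}) proved that in each dimension $\mathcal{CH}_k=\mathcal H$ for $k$ large. Takagi (\cite{Tak}), following Sekigawa, gave complete non-compact manifolds in $\mathcal{CH}_0\setminus\mathcal H$. Compact ones are found among the isoparametric hypersurfaces of OT-FKM type (\cite{FKM}), and \cite{BFZ} lists these as the only known compact examples. Two conjectures express the expectation that such spaces are scarce.
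\begin{itemize}
\item[(I)] (Gromov; cf. \cite{Ber}, \cite{TV2}.) On a closed manifold, the metrics with a prescribed $0$-model form a finite-dimensional set modulo diffeomorphisms.
\item[(II)] (cf. \cite{DM}, \cite{GN2}.) $\mathcal{CH}_1=\mathcal H$.
\end{itemize}
The analogue of (I) for non-compact manifolds is false (cf. \cite{KTV}). Conjecture (II) is true in dimensions at most four (\cite{SSV}), while for indefinite metrics it fails to every order (\cite{GN1}). Meusers (\cite{Meu}) showed that the Singer invariant of a \emph{homogeneous} space can be arbitrarily large. On the side of rigidity, Tricerri and Vanhecke (\cite{TV1}) proved that a metric with the $0$-model of an irreducible symmetric space is locally symmetric. Their argument applies to any Einstein symmetric space.

This singles out the setting most favourable to the conjectures: \emph{do (I) and (II) hold for closed simply-connected manifolds of positive Ricci curvature, at least when the curvature tensor is close to that of an Einstein symmetric space?} We shall see that neither does.

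Our argument has a parallel in the work of Tang and Yan (\cite{TY}) on a problem of Besse. Their examples are focal submanifolds of isoparametric foliations. The algebraic structure of the shape operators forces, through the Gauss equation, a curvature identity at every point. Homogeneity is then excluded by locating the points where a curvature function is extremal. Two similar steps appear below, for submanifolds obtained by bending a homogeneous one along an isoparametric foliation.

Let us recall the facts needed about such foliations (cf. \cite{Mun}, \cite{CR}). A connected isoparametric hypersurface of $S^d$ with $p$ distinct principal curvatures lies in a level set of a homogeneous polynomial of degree $p$. We call the restriction $h:S^d\to[-1,1]$ of this polynomial a \emph{Cartan--M\"unzner function}. The focal submanifolds $B_\pm=h^{-1}(\pm1)$ are connected, and
\begin{equation}\label{CM}
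|\nabla h|^2=p^2(1-h^2),\qquad h=\pm\cos\big(p\cdot\mathrm{dist}(\cdot,B_\pm)\big).
\end{equation}
A coordinate function is the simplest example. The functions of OT-FKM type are $h=1-2\sum_\alpha\langle P_\alpha x,x\rangle^2$, where $\{P_\alpha\}$ is a symmetric Clifford system.

Throughout the paper we fix integers $d\geq2$, $k\geq0$ and $p\geq1$. We let $N$ be the dimension of the space of polynomial functions on $S^d$ of degree at most $p(k+2)$, and put
$$\widetilde M=S^d\times\Spin(N).$$
Functions on $S^d$ are also regarded as functions on $\widetilde M$, and $|\nabla h|$ always refers to the unit sphere. Our first result allows any polynomial $h$.

\begin{thm}\label{main}
Let $\bar g$ be the product of a round metric on $S^d$ and a bi-invariant metric on $\Spin(N)$. Every $C^\infty$-neighbourhood of $\bar g$ contains a homogeneous metric $g_0$ with the following property. To each polynomial $h:S^d\to[-1,1]$ of degree at most $p$ and each $w\in C^\infty([-1,1])$ there corresponds a metric $g_{h,w}$ on $\widetilde M$ such that
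\begin{itemize}
\item[(i)] $g_{h,w}$ depends continuously on $w$, equals $g_0$ when $w=0$, and is real analytic when $w$ is;
\item[(ii)] at every point, $g_{h,w}$ has the same $k$-model as $g_0$;
\item[(iii)] with constants $C_0\geq0$ and $C_1>0$ independent of $h$ and $w$,
$$|\nabla^{k+1}R|^2=C_0+C_1\,w(h)^2\,|\nabla h|^{2k+6}.$$
\end{itemize}
\end{thm}

For isoparametric $h$ these metrics can be classified.

\begin{thm}\label{class}
Let $h,h'$ be Cartan--M\"unzner functions of degree $p$ on $S^d$, and let $w,w'$ be positive. Then $g_{h,w}$ and $g_{h',w'}$ are isometric if and only if there are $a\in O(d+1)$ and $\epsilon=\pm1$ with
$$h'\circ a=\epsilon h,\qquad w'(\epsilon t)=w(t)\quad(-1\leq t\leq1).$$
\end{thm}

\begin{rem}
In particular, incongruent OT-FKM foliations of the same sphere give non-isometric metrics with one and the same $k$-model.
\end{rem}

The next two propositions show that the examples do not split and can be very far from homogeneous.

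\begin{prop}\label{irr}
No open subset of $(\widetilde M,g_{h,w})$ is a Riemannian product.
\end{prop}

\begin{prop}\label{cohom}
Let $p\geq2$, $w>0$ and $h=\sum_jc_jx_j^2$ with distinct $c_j\in[-1,1]$. Then the isometry group of $g_{h,w}$ has cohomogeneity $d$.
\end{prop}

Taking for $h$ a coordinate function on $S^2$, we obtain the answer to our question.

\begin{thm}\label{answer}
Let $k\geq0$ and $0<\tau<1$. The manifold $S^2\times\Spin((k+3)^2)$ carries an infinite-dimensional family of pairwise non-isometric, irreducible, real analytic metrics with
$$(1-\tau)g\leq\mathrm{Ric}\leq(1+\tau)g,$$
all of which have the same $k$-model at all points, and none of which belongs to $\mathcal{CH}_{k+1}$. The family accumulates at a homogeneous metric with that $k$-model, and it is not relatively compact modulo diffeomorphisms.
\end{thm}

\begin{rem}
The smallest example has dimension $38$ for $k=0$, and $122$ for $k=1$. We do not decide what happens for simply-connected manifolds of lower dimension, for Einstein metrics, or for metrics of non-negative sectional curvature.
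\end{rem}

\begin{rem}
Two ingredients of the construction are classical. The map $\varphi$ of Section 2 is a variant of the standard immersions of spheres (\cite{dCW}). The bending imitates the deformation of a curve which changes only its last Frenet curvature.
\end{rem}

\section{\textbf{Bending along the level sets}}

Put $r=k+2$. Let $\mathcal P$ be the space of polynomial functions on $S^d$ of degree at most $pr$, with the $L^2$ inner product of the invariant probability measure. Since $pr\geq2$ and $d\geq2$,
\begin{equation}\label{N}
N=\dim\mathcal P\geq\tfrac12(d+1)(d+4)\geq2d+5.
\end{equation}
Let $E=\mathcal P\oplus\R e$ be the orthogonal sum with a line spanned by a unit vector $e$. Let $H\cong SO(N)$ be the stabilizer of $e$ in $SO(E)$. The group $O(d+1)$ acts orthogonally on $E$ by $\rho(a)f=f\circ a^{-1}$ for $f\in\mathcal P$ and $\rho(a)e=e$.

On $\mathrm{End}(E)$ we use the inner product $\langle A,A'\rangle=\frac12\mathrm{tr}(A^tA')$, and we write $y\wedge z=zy^t-yz^t$ for $y,z\in E$. Then
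\begin{equation}\label{wedge}
\langle\Xi,y\wedge z\rangle=\langle\Xi y,z\rangle\qquad\text{for }\Xi\in\mathfrak{so}(E).
\end{equation}
After a rescaling, the metric $\bar g$ of Theorem \ref{main} is the lift of the metric $\lambda^2|dx|^2+|db|^2$ on $S^d\times H$, for some $\lambda>0$. Our ambient space is the Euclidean space
$$\mathcal E=\R^{d+1}\oplus\mathrm{End}(E),\qquad|(x,A)|^2=\lambda^2|x|^2+|A|^2.$$

\subsection{Principal bundles as submanifolds}
For a smooth map $\psi$ from $S^d$ to the unit sphere of $E$, set
$$M(\psi)=\{(x,A)\in S^d\times SO(E)~|~Ae=\psi(x)\}\subset\mathcal E.$$
This is a principal $H$-bundle $\pi:M(\psi)\to S^d$, the pull-back of $SO(E)\to SO(E)/H$. Its tangent space at $(x,A)$ is
\begin{equation}\label{tangent}
\{(X,\Xi A)~|~X\in T_xS^d,~\Xi\in\mathfrak{so}(E),~\Xi\psi(x)=d\psi(X)\}.
\end{equation}
The fibres are cosets of $H$. They are totally geodesic in $S^d\times SO(E)$, hence in $M(\psi)$. Denote their tangent distribution by $\mathcal V$.

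By (\ref{wedge}), the lift of $X$ orthogonal to $\mathcal V$ is
\begin{equation}\label{lift}
X^*=\big(X,(\psi\wedge d\psi(X))A\big),\qquad|X^*|^2=\lambda^2|X|^2+|d\psi(X)|^2.
\end{equation}
So the horizontal distribution is the pull-back of the canonical connection of the sphere $SO(E)/H$. The curvature of that connection gives
\begin{equation}\label{bracket}
[X^*,Y^*]^{\mathcal V}=\pm\big(0,(d\psi(X)\wedge d\psi(Y))A\big).
\end{equation}

\subsection{The homogeneous metric}
Let $f_1=1,f_2,\dots,f_N$ be an orthonormal basis of $\mathcal P$, and put $\xi(x)=\sum_{i\geq2}f_i(x)f_i$. Then $\xi(ax)=\rho(a)\xi(x)$, so $|\xi|$ is constant. For $\delta>0$ define
$$\varphi(x)=\frac{f_1+\delta\xi(x)}{n}\in\mathcal P,\qquad n=(1+\delta^2|\xi|^2)^{1/2}.$$
This is an equivariant map into the unit sphere. For $f\in\mathcal P$ with mean value $\bar f$, the vector $\widehat f=n\big(\bar f+\delta^{-1}(f-\bar f)\big)$ satisfies
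\begin{equation}\label{repro}
\langle\varphi(x),\widehat f\,\rangle=f(x).
\end{equation}
As $\mathcal P$ contains the linear functions, $\varphi$ is an immersion. By equivariance, $|d\varphi(X)|^2=c|X|^2$ for a constant $c>0$. We put $\mu^2=\lambda^2+c$.

Let $M=M(\varphi)$, and let $g_0$ be its induced metric. The group $K=SO(d+1)\times H$ acts on $\mathcal E$ by the linear isometries
$$(a,b)\cdot(x,A)=(ax,\rho(a)Ab^{-1}).$$
It preserves $M$, and it is transitive on the horizontal unit vectors of $M$. In particular $g_0$ is homogeneous.

Since $\varphi(x)\perp e$, the map
$$(x,b)\longmapsto\big(x,\exp(\tfrac\pi2\,e\wedge\varphi(x))\,b\big)$$
is a real analytic diffeomorphism $S^d\times H\to M$. We use it to identify the universal cover of $M$ with $\widetilde M$, and we denote metrics on $M$ and their lifts by the same letters. As $\delta\to0$, the map $\varphi$ tends to the constant map $f_1$ in $C^\infty$, and so $g_0\to\bar g$ in $C^\infty$. From now on $\delta>0$ is fixed so small that $g_0$ lies in the prescribed neighbourhood of $\bar g$.

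\subsection{The bent metrics}
Let $h$ and $w$ be as in Theorem \ref{main}. For $t\in[-1,1]$ the function $(h-t)^r$ belongs to $\mathcal P$. Put
$$\nu_t=\widehat{(h-t)^r},\qquad\Omega(t)=w(t)\,\nu_t\wedge e\in\mathfrak{so}(E).$$
By (\ref{repro}),
\begin{equation}\label{key}
\Omega(t)\varphi(x)=w(t)\,(h(x)-t)^r\,e.
\end{equation}
Thus the infinitesimal rotation $\Omega(t)$ displaces $\varphi$ by an amount that vanishes to order $r$ along the level set $h^{-1}(t)$. The whole construction rests on this property.

Let $Q:[-1,1]\to SO(E)$ solve $Q'=Q\Omega$ with $Q(0)=I$, and define
$$\varphi_w(x)=Q(h(x))\varphi(x).$$
The map $F(x,A)=(x,Q(h(x))A)$ is a diffeomorphism of $M$ onto $M(\varphi_w)$. We define $g_{h,w}$ to be the metric induced by $F$. Explicitly,
\begin{equation}\label{metric}
g_{h,w}=\lambda^2|dx|^2+\big|dA+\Omega(h(x))A\,dh\big|^2.
\end{equation}
Part (i) of Theorem \ref{main} is evident from this formula. So is the fact that $H$ acts isometrically from the right.

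Below, $O_j$ denotes a smooth function whose derivatives of order less than $j$ vanish at the point under consideration.

\begin{lem}\label{contact}
Fix $x_0\in S^d$, and put $t_0=h(x_0)$ and $\psi=Q(t_0)^{-1}\varphi_w$. Then at $x_0$
$$\psi=\varphi+\varepsilon\,e+O_{r+2},\qquad\text{where }\ \varepsilon=\frac{w(t_0)}{r+1}\,(h-t_0)^{r+1}.$$
\end{lem}

\begin{proof}
Integrating $Q'=Q\Omega$ and using (\ref{key}), we get
$$\psi(x)-\varphi(x)=\int_{t_0}^{h(x)}(h(x)-t)^r\,w(t)\,Q(t_0)^{-1}Q(t)e\;dt.$$
Now $w(t)Q(t_0)^{-1}Q(t)e$ equals $w(t_0)e$ plus $(t-t_0)$ times a smooth function of $t$. The first term contributes $\varepsilon(x)e$. The second contributes $(h(x)-t_0)^{r+2}$ times a smooth function.
\end{proof}

In particular $|d\varphi_w(X)|=|d\varphi(X)|$ for all $X$. By (\ref{lift}), $\pi$ is therefore a Riemannian submersion with totally geodesic fibres from $(M,g_{h,w})$ onto the round sphere of radius $\mu$, for all $h$ and $w$.

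\section{\textbf{Curvature homogeneity up to order $k$}}

This section proves parts (ii) and (iii) of Theorem \ref{main}. For symmetric bilinear forms $\alpha$ and $\beta$ we write
\begin{align*}
(\alpha\odot\beta)(X,Y,U,V)={}&\alpha(X,V)\beta(Y,U)+\alpha(Y,U)\beta(X,V)\\
&-\alpha(X,U)\beta(Y,V)-\alpha(Y,V)\beta(X,U).
\end{align*}

\subsection{The Gauss equation}

\begin{lem}\label{gauss}
Let $\iota$ and $G$ be immersions of a neighbourhood of a point $q$ into $\mathcal E$ such that, at $q$,
$$G=\iota+\varepsilon\eta+O_{r+2}.$$
Here $r\geq2$, the scalar function $\varepsilon$ is $O_{r+1}$, and $\eta$ is a smooth $\mathcal E$-valued function with $\eta(q)$ normal to $\iota$. Let $\Theta$ be the $(r+1)$-th derivative of $\varepsilon$ at $q$, and let $\beta=\langle\II_\iota,\eta\rangle$ at $q$, where $\II$ is the second fundamental form. Then at $q$ the two induced metrics agree, so do their tensors $\nabla^jR$ for $j\leq r-2$, and
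$$(\nabla^{r-1}R_G-\nabla^{r-1}R_\iota)(Z_1,\dots,Z_{r-1})=\Theta(Z_1,\dots,Z_{r-1},\cdot,\cdot)\odot\beta.$$
\end{lem}

\begin{proof}
Regard $\II$ as an $\mathcal E$-valued tensor, and differentiate it componentwise with respect to a fixed basis of $\mathcal E$. In local coordinates $\II_\iota=(\partial^2\iota)^\perp$. The normal projection depends only on the $1$-jet of $\iota$, and the Christoffel symbols only on its $2$-jet. Hence
$$\nabla^j\II_\iota=(\partial^{j+2}\iota)^\perp+(\text{a universal function of the $(j+1)$-jet of }\iota),$$
and likewise for $G$. The $r$-jets of $\iota$ and $G$ agree at $q$, and their derivatives of order $r+1$ differ by $\Theta\,\eta(q)$. So at $q$ we have $\nabla^j\II_G=\nabla^j\II_\iota$ for $j\leq r-2$, and
$$\nabla^{r-1}\II_G-\nabla^{r-1}\II_\iota=\Theta\,\eta(q).$$
It remains to apply the Leibniz rule to the Gauss equation
$$R(X,Y,U,V)=\langle\II(X,V),\II(Y,U)\rangle-\langle\II(X,U),\II(Y,V)\rangle.\qedhere$$
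\end{proof}

\subsection{The $k$-model}
Let $\iota:M\to\mathcal E$ be the inclusion, and define along $M$
$$\eta(x,A)=\big(0,(\varphi(x)\wedge e)A\big).$$
This field is $K$-equivariant. It is normal to $M$, because by (\ref{wedge}) and (\ref{tangent})
$$\langle(X,\Xi A),\eta\rangle=\langle\Xi\varphi,e\rangle=\langle d\varphi(X),e\rangle=0.$$
We put $\beta=\langle\II_\iota,\eta\rangle$.

Fix $q=(x_0,A_0)\in M$, and let $t_0$, $\psi$ and $\varepsilon$ be as in Lemma \ref{contact}. Left multiplication of the second component by $Q(t_0)^{-1}$ is an isometry of $\mathcal E$. It carries $M(\varphi_w)$ to $M(\psi)$, and $F(q)$ to $q$. Hence $(M,g_{h,w},q)$ is isometric to $(M(\psi),q)$ as a pointed manifold.

For $x$ near $x_0$, the rotation
$$U=I+\varphi\wedge\psi+\frac{(\varphi\wedge\psi)^2}{1+\langle\varphi,\psi\rangle}$$
takes $\varphi(x)$ to $\psi(x)$. So $G(x,A)=(x,U(x)A)$ maps a neighbourhood of $q$ in $M$ diffeomorphically onto a neighbourhood of $q$ in $M(\psi)$. Lemma \ref{contact} gives $U=I+\varepsilon\,\varphi\wedge e+O_{r+2}$, that is,
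$$G=\iota+\varepsilon\eta+O_{r+2}\qquad\text{at }q.$$
Since $r-2=k$, Lemma \ref{gauss} shows that $g_{h,w}$ and $g_0$ have the same $k$-model at $q$. As $g_0$ is homogeneous, this proves part (ii).

\subsection{The next derivative}
In the present situation $\Theta=r!\,w(t_0)\,dh^{\otimes(r+1)}$. Let $T$ be the tensor $\nabla^{k+1}R$ of $g_0$ at $q$. By Lemma \ref{gauss}, a linear isometry carries the tensor $\nabla^{k+1}R$ of $g_{h,w}$ at $q$ to $T+D$, where
\begin{equation}\label{D}
D=r!\,w(t_0)\;dh^{\otimes(r-1)}\otimes\big((dh\otimes dh)\odot\beta\big).
\end{equation}
The next two lemmas refer to the metric $g_0$.

\begin{lem}\label{orth}
$\langle T,D\rangle=0$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the reflection of $E$ which fixes $\mathcal P$ and sends $e$ to $-e$. Put $b=A_0^{-1}\Sigma A_0$. Then $\det b=-1$, and $be=e$ because $A_0e=\varphi(x_0)\in\mathcal P$. Therefore
$$\sigma(x,A)=(x,\Sigma Ab)$$
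is a linear isometry of $\mathcal E$ which preserves $M$, fixes $q$, and satisfies $\pi\circ\sigma=\pi$. Moreover
$$\sigma(\eta(q))=\big(0,\Sigma(\varphi(x_0)\wedge e)\Sigma A_0\big)=-\eta(q).$$
Hence at $q$ we have $\sigma^*T=T$, $\sigma^*dh=dh$ and $\sigma^*\beta=-\beta$. So $\sigma^*D=-D$, and the claim follows.
\end{proof}

\begin{lem}\label{kappa}
Let $\theta$ be a unit covector of $M$ which vanishes on $\mathcal V$. Then $\kappa=|(\theta\otimes\theta)\odot\beta|^2$ is positive, and depends neither on $\theta$ nor on its base point.
\end{lem}

\begin{proof}
The group $K$ preserves $\beta$ and is transitive on such covectors, so $\kappa$ is a constant. For $v,v'\in\ker\theta$ we have
$$\big((\theta\otimes\theta)\odot\beta\big)(\theta^\sharp,v,v',\theta^\sharp)=\beta(v,v').$$
It therefore suffices to find such $v,v'$ with $\beta(v,v')\neq0$.

Let $(x,A)$ be the base point. As $d\geq2$, there is a non-zero $X\in T_xS^d$ with $\theta(X^*)=0$. The vector $y=d\varphi(X)$ is non-zero and orthogonal to both $\varphi=\varphi(x)$ and $e$. Take
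$$v=\big(0,(y\wedge e)A\big)\in\mathcal V,\qquad v'=X^*=\big(X,(\varphi\wedge y)A\big).$$
The derivative of $\eta$ in the direction $v$ is
$$d\eta(v)=\big(0,(\varphi\wedge e)(y\wedge e)A\big)=(0,-\varphi y^tA).$$
Consequently
$$\beta(v,v')=-\langle d\eta(v),v'\rangle=\langle\varphi y^t,\;y\varphi^t-\varphi y^t\rangle=-\tfrac12|y|^2\neq0.\qedhere$$
\end{proof}

The covector $dh$ on $M$ vanishes on $\mathcal V$ and has length $\mu^{-1}|\nabla h|$. Combining (\ref{D}) with Lemmas \ref{orth} and \ref{kappa}, we find for $g_{h,w}$
$$|\nabla^{k+1}R|^2=|T|^2+(r!)^2\kappa\,\mu^{-2r-2}\,w(h)^2|\nabla h|^{2r+2}.$$
Here $|T|^2$ is constant because $g_0$ is homogeneous, and $2r+2=2k+6$. This is part (iii), and Theorem \ref{main} is proved. \hfill$\Box$

\section{\textbf{Recovering the foliation from the metric}}

We use the following theorem of Berndt and Olmos (\cite{BO}): \emph{in an irreducible Riemannian symmetric space, a proper totally geodesic submanifold has codimension at least the rank.} Equivalently, a proper subspace of the tangent space which is closed under $(U,V,W)\mapsto R(U,V)W$ has codimension at least the rank.

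\begin{lem}\label{vertical}
Let $\Phi$ be a linear isometry between tangent spaces of $(\widetilde M,g_{h,w})$ and $(\widetilde M,g_{h',w'})$ which preserves the curvature tensors. Then $\Phi(\mathcal V)=\mathcal V$.
\end{lem}

\begin{proof}
The fibres are totally geodesic, so $\mathcal V$ and $\Phi^{-1}(\mathcal V)$ are both closed under $R$. Their intersection is then closed under the curvature tensor of the fibre $\Spin(N)$, and it has codimension at most $d$ in $\mathcal V$. By (\ref{N}), $\Spin(N)$ is an irreducible symmetric space of rank $\lfloor N/2\rfloor>d$. Hence the intersection is all of $\mathcal V$.
\end{proof}

An isometry from $g_{h,w}$ to $g_{h',w'}$ thus maps fibres to fibres. It descends to an isometry of the base, which is an element $a\in O(d+1)$. By Theorem \ref{main} (iii),
\begin{equation}\label{descend}
\big(w'(h')^2|\nabla h'|^{2k+6}\big)\circ a=w(h)^2|\nabla h|^{2k+6}.
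\end{equation}

\vspace{2mm}
\noindent\emph{Proof of Theorem \ref{class}.} Suppose that the two metrics are isometric, and let $a$ be as in (\ref{descend}). Since $w$ and $w'$ are positive, (\ref{CM}) and (\ref{descend}) show that $a$ maps $B_+\cup B_-$ onto the union $B'_+\cup B'_-$ of the focal submanifolds of $h'$. All four sets are connected, so $a(B_+)$ is $B'_+$ or $B'_-$. The second formula in (\ref{CM}) gives $h'\circ a=\epsilon h$ with $\epsilon=\pm1$. Now (\ref{descend}) reads
$$\big(w'(\epsilon t)^2-w(t)^2\big)(1-t^2)^{k+3}=0\qquad(-1\leq t\leq1),$$
whence $w'(\epsilon t)=w(t)$.

For the converse, we read off three facts from (\ref{metric}).
\begin{itemize}
\item[(1)] For $a\in O(d+1)$, the map $(x,A)\mapsto(ax,\rho(a)A\rho(a)^{-1})$ is an isometry from $g_{h,w}$ to $g_{h\circ a^{-1},w}$.
\item[(2)] Let $\Sigma$ be as in the proof of Lemma \ref{orth}, and let $b\in O(E)$ satisfy $be=e$ and $\det b=-1$. Then $(x,A)\mapsto(x,\Sigma Ab)$ is an isometry from $g_{h,w}$ to $g_{h,-w}$.
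\item[(3)] $g_{-h,w}=g_{h,w^*}$, where $w^*(t)=(-1)^{r+1}w(-t)$.
\end{itemize}
These isometries lift to $\widetilde M$, and together they give the converse. \hfill$\Box$

\begin{rem}
Let $h$ be a Cartan--M\"unzner function and $w>0$. Since $\pi$ is a Riemannian submersion with totally geodesic fibres, $h$ is an isoparametric function on $(\widetilde M,g_{h,w})$. Its focal submanifolds $B_\pm\times\Spin(N)$ form exactly the set where $|\nabla^{k+1}R|$ is minimal. This set plays the part of the locus of maximal Ricci curvature in \cite[Proposition 1.2]{TY}.
\end{rem}

\section{\textbf{Counterexamples with positive Ricci curvature}}

We first prove the two propositions of the Introduction.

\vspace{2mm}
\noindent\emph{Proof of Proposition \ref{irr}.} Suppose that on a connected open set the tangent bundle is an orthogonal sum $D_1\oplus D_2$ of parallel distributions. The reflection in $D_1$ preserves the curvature tensor, so by Lemma \ref{vertical}
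$$\mathcal V=(\mathcal V\cap D_1)\oplus(\mathcal V\cap D_2).$$
Both summands are invariant under the operators $R(U,V)$ with $U,V\in\mathcal V$. On $\mathcal V$ these operators span the adjoint representation of the simple Lie algebra $\mathfrak{so}(N)$. Hence one summand vanishes. By continuity we may assume that $\mathcal V\subset D_1$ throughout, so that $D_2$ is horizontal.

Let $X$ be a section of $D_2$ and $Y$ a horizontal field. Then $\nabla_YX$ lies in $D_2$, so its vertical part vanishes. By O'Neill's formula this vertical part is $\frac12[Y,X]^{\mathcal V}$. Since $\varphi_w$ is an immersion, (\ref{bracket}) shows that it is non-zero wherever $X$ and $Y$ are linearly independent. As $d\geq2$, this forces $X=0$. Therefore $D_2=0$. \hfill$\Box$

\vspace{2mm}
\noindent\emph{Proof of Proposition \ref{cohom}.} The critical points of $h$ on $S^d$ are the $2(d+1)$ points on the coordinate axes. By (\ref{descend}), every isometry of $g_{h,w}$ descends to an orthogonal map permuting them. For an isometry in the identity component, the permutation is trivial, and so the orthogonal map is the identity. On the other hand, $\Spin(N)$ acts isometrically and is transitive on each fibre. The orbits of the identity component are thus the fibres, which have codimension $d$. \hfill$\Box$

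\vspace{2mm}
\noindent\emph{Proof of Theorem \ref{answer}.} Take $d=2$, $p=1$ and $h=x_3$, so that $N=(k+3)^2$. Choose $\bar g$ Einstein with $\mathrm{Ric}=\bar g$. Choose $g_0$ so close to $\bar g$ that its Ricci eigenvalues lie in $[1-\tau,1+\tau]$. Let $w$ range over the even polynomials which are positive on $[-1,1]$.

By Theorem \ref{main}, the metrics $g_{h,w}$ are real analytic and have the $k$-model of $g_0$ everywhere. In particular they have the same Ricci eigenvalues as $g_0$. The function
$$|\nabla^{k+1}R|^2=C_0+C_1w(x_3)^2(1-x_3^2)^{k+3}$$
is not constant, so none of them lies in $\mathcal{CH}_{k+1}$, and none is locally homogeneous. They are irreducible by Proposition \ref{irr}, and pairwise non-isometric by Theorem \ref{class}.

For every $m$, the functions $w=1+s_1t^2+\dots+s_mt^{2m}$ with $s\in[0,1]^m$ give a continuous injection of the $m$-cube into the space of metrics modulo diffeomorphisms. That space is Hausdorff, so the injection is an embedding. The family is therefore infinite-dimensional.

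Finally, $g_{h,sw}\to g_0$ in $C^\infty$ as $s\to0$, while $\max|\nabla^{k+1}R|\to\infty$ as $s\to\infty$. This gives the last two assertions. \hfill$\Box$

\begin{rem}
Multiply these examples by a round sphere of dimension at least $2$ with $\mathrm{Ric}=g$. By the uniqueness of the de Rham decomposition, the products remain pairwise non-isometric. Hence, for each $k$, all conclusions of Theorem \ref{answer} except irreducibility hold on a closed simply-connected manifold of every sufficiently large dimension. For $k=0$ this covers every dimension $n\geq40$.
\end{rem}

\end{document}
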